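\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\usepackage{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Ost}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Sm}{\mathbf{Sm}_k}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ueta}{{\underline{\eta}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\beps}{{\bar\varepsilon}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\begin{document}

\title{A short proof of the Thom--Kazarian principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

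\begin{abstract}
We give a short proof of Ohmoto's theorem that the target multi-singularity
loci classes of a proper morphism between smooth varieties are expressed by
Kazarian's universal polynomials. The proof stays within Chow groups and uses
no algebraic cobordism, cohomology operations or resolution of singularities.
It rests on two formal properties of the classes, one blow-up, and an
idempotent in an equivariant Chow ring. The same argument gives integer
coefficients, and it proves the source formula for all proper maps of any
codimension, a case which Ohmoto left open.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

To count the tritangent planes of a surface, or the $r$-nodal curves in a
linear system, one looks for the fibers of a map $f:X\to Y$ which contain $r$
points of prescribed singularity types $\eta_1,\dots,\eta_r$. The tuple
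$\ueta=(\eta_1,\dots,\eta_r)$ is called a \emph{multi-singularity type}. For a
proper map between smooth varieties it determines a class $n_\ueta(f)$ in $Y$,
which records the common image of the points, and a class $m_\ueta(f)$ in $X$,
which records the first point. Write
\[
\kappa=\dim Y-\dim X,\qquad c(f)=c(f^*TY-TX)
\]
for the \emph{codimension} and the \emph{quotient Chern class} of $f$.

Guided by complex cobordism, Kazarian \cite{Kaz} found that these classes should
have the form
\begin{align}
n_\ueta(f)&=\sum f_*(R_{J_1})\cdots f_*(R_{J_s}),\label{target}\\
m_\ueta(f)&=\sum R_{J_1}\cdot f^*f_*(R_{J_2})\cdots f^*f_*(R_{J_s}).\label{source}
\end{align}
Both sums are over the unordered partitions
$\{1,\dots,r\}=J_1\sqcup\dots\sqcup J_s$ into non-empty sets, with $J_1$ the
block containing $1$. The \emph{residual polynomial} $R_J$ is a polynomial in
the $c_i(f)$ which depends only on $\kappa$ and $(\eta_j)_{j\in J}$. This is the
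\emph{Thom--Kazarian principle}.

Ohmoto \cite{Ohm} defined the two classes for arbitrary proper maps by means of
Hilbert schemes, and proved \eqref{target} in rational Chow groups in
characteristic zero. To our knowledge his is the only earlier proof in this
generality. It lifts the classes to algebraic cobordism by resolving certain
subsets of Hilbert schemes, shows that they are invariant under double-point
degenerations, and applies Vishik's classification of cohomology operations. A
separate argument with stratifications then gives \eqref{source} for a
restricted class of locally stable maps with $\kappa\ge0$.

We prove \eqref{source} directly for every proper map, and \eqref{target}
follows by push-forward. The precise statements are Theorems \ref{thm1} and
\ref{thm2}. Formula \eqref{source} can always be solved recursively for
\emph{residual classes} $\rho_J(f)\in\CH^*(X)$, so the task is to show that
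these are polynomials in $c(f)$. This takes four steps.

\begin{itemize}
\item[(i)] We keep all $r$ points, and obtain a class $\mu$ on
$X\times_Y\dots\times_YX$ for which $f$ need not be proper. It commutes with
transverse base change, and it factors as a product where two groups of points
are disjoint (\S\ref{formal}). The later steps use nothing else about Hilbert
schemes or singularities.

\item[(ii)] Let $\iota:B\hookrightarrow X$ be a smooth closed subvariety which
$f$ embeds in $Y$, with normal bundles $E$ in $X$ and $F$ in $Y$. By deformation
to the normal bundle, the restriction of $\mu$ to $B$ is a universal polynomial
in $c(E)$ and $c(F)$ (\S\ref{local}).

\item[(iii)] If the Euler class $e(E)$ is invertible, then $\iota_*(1/e(E))$ is
an idempotent. By factorization, an idempotent splits the residual classes just
as a connected component of $X$ would (\S\ref{splitting}). Hence
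$\iota^*\rho_J$ is determined by the classes in (ii).

\item[(iv)] After blowing up the diagonal in $X\times X\times\{0\}\subset
X\times X\times\bA^1$, the whole of $X$ becomes such a subvariety $B$, and its
$\mathbb{G}_m$-equivariant Euler class is invertible (\S\ref{blowup}). Thus
$\rho_J(f)$ is a polynomial in $c(TX)$ and $c(f^*TY)$. One more base change
shows that only their quotient matters (\S\ref{stabilization}).
\end{itemize}

We work over an algebraically closed field $k$ of any characteristic. Schemes
are separated and of finite type over $k$, and $\Sm$ is the category of smooth
equidimensional quasi-projective schemes. Chow groups have integer coefficients,
and $e(E)$ is the top Chern class of $E$. The integer $\kappa$ is fixed, and
$f:X\to Y$ always denotes a morphism of codimension $\kappa$ in $\Sm$, with
$m=\dim X$ and $l=\dim Y$.

Section 2 discusses related work and lists the standard facts we use. Sections 3
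and 4 construct the classes and state the theorems, Section 5 proves them, and
Section 6 contains closing remarks.

\section{Preliminaries}

\subsection{Motivational background}

\subsubsection{\bf Thom polynomials and multiple-point formulas}
For $r=1$, formula \eqref{source} is the existence of the Thom polynomial. Its
dependence on $c(f)$ alone is classically proved by stabilization \cite{Damon},
and our last step is a version of that argument. For $r\ge2$ the models are the
double-point formula \cite[\S9.3]{Fulton} and Kleiman's formulas for maps of
corank one \cite{Kleiman}. The recursive definition of residual classes goes
back to \cite{Kaz}.

From \cite{Ohm} we take the definition of the classes. Their behavior under base
change and disjoint union is also used there. We prove the forms of these two
properties that we need, so no result of \cite{Ohm} is assumed. Showing directly
that the residual class is a Chern polynomial is posed as a problem in
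\cite[\S7.1.10]{Ohm}.

\subsubsection{\bf Tautological integrals}
The closest relatives of our argument concern integrals over Hilbert schemes.
Li \cite{Li} and Rennemo \cite{Rennemo} use factorization to concentrate such an
integral near the small diagonal, and move it to the tangent bundle by a
non-algebraic exponential map. B\'erczi and Szenes \cite{BS} develop this sieve
for the target multiple-point formula of generic holomorphic maps. For
$\dim X\le3$, Nesterov \cite{Nesterov} obtains universality from a wall-crossing
formula whose terms are $\mathbb{G}_m$-equivariant classes on Hilbert schemes of
tangent spaces.

So the idea of combining factorization with a passage to the tangent bundle is
not ours. Neither is the class $\iota_*(1/e(E))$, which is familiar from torus
localization \cite{AB,EG2}. Our contribution is to apply this idempotent to the
residual classes of the blown-up map. It replaces the sieve, and even the
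localization theorem is not needed.

\subsection{A digest of Intersection Theory}\label{digest}
Besides excision, homotopy invariance, the self-intersection formula and
deformation to the normal bundle \cite{Fulton}, we use the following facts.

\begin{itemize}
\item[(F1)] Let $\varphi$ be a regular embedding or a morphism in $\Sm$. The
refined Gysin maps $\varphi^!$ commute with proper push-forward, flat pull-back,
exterior products and one another. They do not change if $\varphi$ is replaced
by a base change of the same kind and codimension \cite[\S\S6.2--6.6]{Fulton}.
If $\varphi$ is a regular embedding of codimension $d$, and its fiber product $W$
with an equidimensional scheme $V$ is reduced of pure dimension $\dim V-d$, then
$\varphi^![V]=[W]$ \cite[Prop.~7.1]{Fulton}.

\item[(F2)] A morphism $W\to M$ with $M\in\Sm$ makes $\CH_*(W)$ a module over
$\CH^*(M)$, compatibly with the operations in (F1). If $\iota:B\to M$ is a closed
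embedding in $\Sm$ and $\iota':W\times_MB\to W$ is its base change, then
$(\iota_*b)\cap\alpha=\iota'_*(b\cap\iota^!\alpha)$
\cite[\S8.1, \S17.4]{Fulton}.

\item[(F3)] Suppose that a class in $\CH^d(B)$ is assigned to every pair of
vector bundles of fixed ranks on every $B\in\Sm$, compatibly with pull-back.
Then it is given by a fixed integer polynomial in their Chern classes
\cite[Thm.~1.3]{Totaro}.

\item[(F4)] The Chern numbers of the $d$-dimensional products of projective
spaces form a non-singular square matrix \cite[Thm.~16.7]{MS}.

\item[(F5)] Let $T=\mathbb{G}_m$. For a $T$-scheme $W$ put
$W_N=(W\times(\bA^{N+1}\setminus0))/T$, a bundle over $\bP^N$ with fiber $W$. The
Gysin maps of $\bP^N\subset\bP^{N+1}$ identify the groups $\CH_{q+N}(W_N)$ for
large $N$, and their common value is $\CH^T_q(W)$ \cite{EG}. These groups form a
module over $\Z[t]$, where $t$ is the first Chern class of the weight one
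representation. If $T$ acts trivially on $B\in\Sm$, then
$\CH_T^*(B)=\CH^*(B)[t]$, and forgetting the action sets $t=0$.
\end{itemize}

\section{Hilbert schemes}

\subsection{Maps from a finite scheme}\label{weil}
Let $Z\to S$ be finite and flat of degree $n$, and let $Y\in\Sm$. We write $Y^Z$
for the $S$-scheme whose points with values in $S'\to S$ are the morphisms
$Z\times_SS'\to Y$. This Weil restriction exists, and it is separated and smooth
over $S$ \cite[\S7.6]{BLR}. Its relative tangent space at $g:Z_s\to Y$ is
$H^0(Z_s,g^*TY)$, so its relative dimension is $n\dim Y$.

\subsection{Geometric subsets}
A singularity type enters the theory only through a finite local algebra. We
therefore use the following definition, which covers all the types in \cite{Ohm}
(see Remark \ref{types}).

\begin{definition}\label{type}
A \emph{multi-singularity type} is a tuple $\ueta=(\eta_1,\dots,\eta_r)$ of
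isomorphism classes of finite local $k$-algebras $Q_1,\dots,Q_r$ such that each
number
\[
\ell(\eta_i):=\kappa\dim_kQ_i+\dim\Aut(Q_i)
\]
is non-negative. We put $\ell(\ueta)=\sum_i\ell(\eta_i)$.
\end{definition}

Fix $\ueta$. For a non-empty subset $I\subset\{1,\dots,r\}$ put
\[
n=\sum_{i\in I}\dim_kQ_i,\qquad \delta=\sum_{i\in I}\dim\Aut(Q_i),\qquad
\ell_I=\kappa n+\delta .
\]
Let $X^{[n]}$ be the Hilbert scheme of $n$ points on $X\in\Sm$. Let
$H_I(X)\subset X^I\times X^{[n]}$ be the closed subscheme of pairs $(x,Z)$ with
$x_i\in Z$ for all $i$. Let $\Xi_I^\circ(X)$ be the set of pairs for which the
$x_i$ are distinct and $\Ost_{Z,x_i}\simeq Q_i$. Its reduced closure
$\Xi_I(X)\subset H_I(X)$ is the \emph{geometric subset} of type
$(\eta_i)_{i\in I}$. It may be empty.

For $I=J\sqcup K$, let $U_{J,K}\subset X^I$ be the open set where $x_i\ne x_j$
for all $i\in J$ and $j\in K$.

\begin{lem}\label{geom}
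\begin{enumerate}
\item $\Xi_I(X)$ has pure dimension $n\dim X-\delta$ and is proper over $X^I$.
\item Suppose that a morphism $X'\to X$ in $\Sm$ carries a family $(x',Z')$ in
$H_I(X')$, over any base scheme, isomorphically onto a family $(x,Z)$ in
$H_I(X)$. Then the first lies in $\Xi_I(X')$ if and only if the second lies in
$\Xi_I(X)$.
\item Let $I=J\sqcup K$ with $J,K\neq\emptyset$. Over $U_{J,K}$, disjoint union
is an isomorphism from $\Xi_J(X)\times\Xi_K(X)$ to $\Xi_I(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
We compare $H_I(X)$ with a scheme of based algebras, as in \cite{Poonen}. Let
$\mathcal A$ be the affine scheme of commutative unital algebra structures on
$k^n$ together with an $I$-tuple of algebra homomorphisms to $k$. Let
$\mathcal Z\to\mathcal A$ be the spectrum of the universal algebra. The algebra
$\prod_{i\in I}Q_i$ with its residue maps defines a $GL_n$-orbit
$O\subset\mathcal A$ of dimension $n^2-\delta$.

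Let $\tilde H\to H_I(X)$ be the $GL_n$-torsor of bases of $H^0(\Ost_Z)$. Then
$\tilde H$ is the open subscheme of $X^{\mathcal Z}$ which parametrizes closed
embeddings. So both morphisms
\[
H_I(X)\longleftarrow\tilde H\longrightarrow\mathcal A
\]
are smooth, of relative dimensions $n^2$ and $n\dim X$. The sets
$\Xi_I^\circ(X)$ and $O$ have the same preimage in $\tilde H$, and smooth
pull-back commutes with reduced closure. Hence $\Xi_I(X)$ and $\overline O$ have
the same scheme-theoretic preimage. This gives the dimension in (1). It also
gives (2): after a local choice of basis, both conditions say that one and the
same morphism to $\mathcal A$ factors through $\overline O$.

On $\Xi_I^\circ(X)$, and hence on its closure, the cycle of $Z$ is
$\sum(\dim_kQ_i)[x_i]$. The Hilbert--Chow morphism is proper, so $\Xi_I(X)$ is
proper over $X^I$.

Over $U_{J,K}$, disjoint union therefore defines a proper morphism
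$\Xi_J(X)\times\Xi_K(X)\to H_I(X)$. It is a monomorphism, because the marked
points determine the two open and closed parts of $Z$. So it is a closed
embedding. Its source is reduced, and the dense subset
$\Xi_J^\circ(X)\times\Xi_K^\circ(X)$ over $U_{J,K}$ maps onto $\Xi_I^\circ(X)$.
This proves (3).
\end{proof}

\begin{rem}[Types of map-germs]\label{types}
In \cite{Ohm}, $k$ has characteristic zero and a type $\eta$ comes from a
$q$-$\mathcal K$-determined germ $g:(\bA^m,0)\to(\bA^l,0)$ which is not a
submersion. Its algebra is $Q=\Ost_{\bA^m,0}/\mathfrak a$ with
$\mathfrak a=(g)+\mm^{q+1}$, and $\ell(\eta)$ denotes its
$\mathcal K_e$-codimension. This agrees with our $\ell(\eta)$, which is therefore
non-negative. Indeed, by Lemma \ref{geom}(1) the ideals at the origin with
quotient $Q$ form a variety of dimension $(n-1)m-\delta$. The contact orbit of
$g$ in the jet space $(\mm/\mm^{q+1})^l$ fibers over this variety, and the fiber
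over $\mathfrak a$ is open in $(\mathfrak a/\mm^{q+1})^l$. So the orbit has
codimension $(n-1)\kappa+\delta$. The $\mathcal K_e$-codimension is this number
plus $\kappa$ \cite{Wall}.

One may also let $\eta_i$ be an \emph{equisingularity type}, that is, an
equidimensional locally closed union $O_i$ of orbits of based algebras. Then $O$
is the union of the orbits of the corresponding products, and $\dim\Aut(Q_i)$ is
to be replaced by $(\dim_kQ_i)^2-\dim O_i$. All statements and proofs remain the
same.
\end{rem}

\section{Thom--Kazarian Principle}

\subsection{Multi-singularity loci classes}
Let $f:X\to Y$ be given, not necessarily proper. Write $X^I_Y\subset X^I$ for the
$I$-fold fiber power of $X$ over $Y$, with projections $\pr_i:X_Y^I\to X$ and
$p:X^I_Y\to Y$.

Let $Z\to S:=\Xi_I(X)$ be the universal subscheme. The restriction $f|_Z$ is a
section $\sigma$ of $Y^Z\to S$, and the constant maps give a morphism
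$\gamma:S\times Y\to Y^Z$. Form the fiber square
\[
\xymatrix{
C_I(f)\ar[r]\ar[d] & S\times Y\ar[d]^{\gamma}\\
S\ar[r]_{\sigma} & Y^Z .
}
\]
The morphism $\gamma$ is a section of evaluation at any $x_i$. Thus $\sigma$ and
$\gamma$ are closed embeddings of smooth $S$-schemes. They are therefore regular,
of codimensions $nl$ and $(n-1)l$, and remain so after any base change of $S$
\cite[B.7]{Fulton}.

The scheme $C_I(f)$ parametrizes the triples $(x,Z,y)$ with $Z\subset f^{-1}(y)$.
It is proper over $X^I_Y$ by Lemma \ref{geom}(1). By (F1) it carries the class
\begin{equation}\label{product}
\sigma^![S\times Y]=\sigma^!\gamma^![Y^Z]=\gamma^![S]\ \in\ \CH_{l-\ell_I}(C_I(f)).
\end{equation}

\begin{definition}\label{classes}
Let $\mu_I(f)\in\CH_{l-\ell_I}(X^I_Y)$ be the push-forward of \eqref{product}. If
$f$ is proper, put
\[
m_I(f)=(\pr_{\min I})_*\,\mu_I(f)\in\CH^{\ell_I-\kappa}(X),\qquad
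n_I(f)=p_*\,\mu_I(f)\in\CH^{\ell_I}(Y).
\]
For $I=\{1,\dots,r\}$ these are the \emph{source and target multi-singularity
loci classes} $m_\ueta(f)$ and $n_\ueta(f)$. We also set $X_Y^\emptyset=Y$,
$\mu_\emptyset=[Y]$ and $n_\emptyset=1$.
\end{definition}

Clearly $f_*m_I(f)=n_I(f)$.

\begin{rem}
These are the classes of \cite[Def.~4.9]{Ohm}. Over the base $X^{[n]}$, taking
graphs identifies $Y^Z$ with an open subscheme of $(X\times Y)^{[n]}$. Then
$\sigma$ is the Hilbert extension map, and $\gamma$ is the embedding of
$X^{[n]}\times Y$ used there. Passing to the ordered Hilbert scheme, or to $S$,
is a base change which does not affect $\sigma^!$, by (F1). Finally, $\Xi_I(X)$
becomes the geometric subset of the ordered Hilbert scheme when each $x_i$ is
repeated $\dim_kQ_i$ times.
\end{rem}

\subsection{Base change and factorization}\label{formal}

\begin{prop}[Base change]\label{basechange}
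Let $\varphi:Y'\to Y$ be a morphism in $\Sm$ transverse to $f$, and let
$f':X'=X\times_YY'\to Y'$ be the induced map. Then
$\mu_I(f')=\varphi^!\mu_I(f)$.
\end{prop}

\begin{proof}
Let $S'\subset\Xi_I(X')$ be the open subscheme where $Z'\to X$ is a closed
embedding. The fibers of $f'$ embed in $X$, so $C_I(f')$ lies over $S'$. A lift
of $Z\hookrightarrow X$ to $X'$ is the same as a lift of $f|_Z$ to $Y'$. Hence
Lemma \ref{geom}(2) gives
\[
S'=S\times_{Y^Z}Y'^Z,\qquad C_I(f')=C_I(f)\times_YY'.
\]
The scheme $S'$ is reduced, and by Lemma \ref{geom}(1) it has pure dimension
$\dim Y'^Z-nl$. So $[S']=\sigma^![Y'^Z]$ by (F1). Let
$\gamma':S\times Y'\to Y'^Z$ be the embedding of the constant maps. By (F1)
again, the class \eqref{product} for $f'$ is
\[
\gamma'^![S']=\gamma'^!\sigma^![Y'^Z]=\sigma^![S\times Y']
=\sigma^!\varphi^![S\times Y]=\varphi^!\sigma^![S\times Y].
\]
Now push forward to $X'^I_{Y'}=X^I_Y\times_YY'$.
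\end{proof}

Let $I=J\sqcup K$. For classes $\alpha$ on $X^J_Y$ and $\beta$ on $X^K_Y$ we
write $\alpha\boxtimes\beta=\Delta_Y^!(\alpha\times\beta)$, where $\Delta_Y$ is
the diagonal of $Y$. This is a class on $X^I_Y$.

\begin{prop}[Factorization]\label{factor}
The classes $\mu_I(f)$ and $\mu_J(f)\boxtimes\mu_K(f)$ have the same restriction
to $X_Y^I\cap U_{J,K}$.
\end{prop}

\begin{proof}
We may assume that $J$ and $K$ are non-empty, and we work over $U_{J,K}$. By
Lemma \ref{geom}(3) we have $S=S_J\times S_K$ and $Z=Z_J\sqcup Z_K$. Hence
$Y^Z=Y^{Z_J}\times Y^{Z_K}$ and $\sigma=\sigma_J\times\sigma_K$, while $\gamma$
is the restriction of $\gamma_J\times\gamma_K$ to the preimage of the diagonal of
$Y$. Therefore
\begin{align*}
\sigma^![S\times Y]
&=(\sigma_J\times\sigma_K)^!\Delta_Y^!\bigl([S_J\times Y]\times[S_K\times Y]\bigr)\\
&=\Delta_Y^!\bigl(\sigma_J^![S_J\times Y]\times\sigma_K^![S_K\times Y]\bigr).
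\end{align*}
The claim follows by push-forward.
\end{proof}

\subsection{Main Theorems}
We give $c_i$ degree $i$. For $J\subset\{1,\dots,r\}$, the symbol $R_J$ in
\eqref{target} and \eqref{source} means the polynomial attached to
$(\eta_j)_{j\in J}$, evaluated at $c(f)$.

\begin{thm}[Target multi-singularity Thom polynomials]\label{thm1}
One can attach to every multi-singularity type $\ueta$ a homogeneous polynomial
$R_\ueta\in\Z[c_1,c_2,\dots]$ of degree $\ell(\ueta)-\kappa$ so that
\[
n_\ueta(f)=\sum f_*(R_{J_1})\cdots f_*(R_{J_s})\quad\text{in }\CH^{\ell(\ueta)}(Y)
\]
for every $\ueta$ and every proper morphism $f:X\to Y$ of codimension $\kappa$ in
$\Sm$. These conditions determine the $R_\ueta$ uniquely, also over $\Q$. The
polynomial $R_\ueta$ does not depend on the order of the entries of $\ueta$.
\end{thm}

\begin{thm}[Source multi-singularity Thom polynomials]\label{thm2}
With the same polynomials,
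\[
m_\ueta(f)=\sum R_{J_1}\cdot f^*f_*(R_{J_2})\cdots f^*f_*(R_{J_s})
\quad\text{in }\CH^{\ell(\ueta)-\kappa}(X)
\]
for every proper morphism $f:X\to Y$ of codimension $\kappa$ in $\Sm$.
\end{thm}

In characteristic zero and with rational coefficients, Theorem \ref{thm1} is
\cite[Thm.~4.17]{Ohm}. (The degree $\ell$ given there is that of $f_*R_\ueta$.)
Theorem \ref{thm2} contains \cite[Thm.~4.18]{Ohm}, which assumes that
$\kappa\ge0$ and that $f$ is admissible.

\section{Proof of Theorems}

\subsection{Residual classes}
Write $J\preceq I$ if $\min I\in J\subset I$. For proper $f$ and non-empty $I$,
define $\rho_I=\rho_I(f)\in\CH^{\ell_I-\kappa}(X)$ by induction on $|I|$ through
\begin{equation}\label{residual}
m_I=\sum_{J\preceq I}\rho_J\cdot f^*n_{I\setminus J}.
\end{equation}
Pushing forward gives $n_I=\sum_{J\preceq I}f_*(\rho_J)\cdot n_{I\setminus J}$.
Iterating this, we obtain \eqref{target} and then \eqref{source}, with $\rho_J$
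in place of $R_J$. So we have to show that $\rho_I(f)$ is a universal polynomial
in $c(f)$.

By Proposition \ref{basechange}, the classes $m_I$ and $n_I$ commute with
transverse base change. Hence so does $\rho_I$.

\subsection{Restriction to a subvariety}\label{local}
By a \emph{triple} we mean morphisms $B\xrightarrow{\iota}X\xrightarrow{f}Y$ in
$\Sm$ such that $\iota$ and $f\iota$ are closed embeddings. Here $f$ need not be
proper. Let $E$ and $F$ be the normal bundles of $\iota$ and $f\iota$. Since
$f\iota$ is an embedding, the scheme $B^I\cap X_Y^I$ is the diagonal copy of $B$.
So the regular embedding $\iota^I:B^I\to X^I$ defines a class
\[
a_I:=(\iota^I)^!\mu_I(f)\in\CH^*(B)\qquad(I\ne\emptyset).
\]

\begin{lem}\label{universal}
The class $a_I$ is an integer polynomial in the Chern classes of $E$ and $F$. The
polynomial depends only on $\kappa$, $(\eta_i)_{i\in I}$ and the rank of $E$.
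\end{lem}

\begin{proof}
By Proposition \ref{basechange} and (F1), $a_I$ commutes with every base change
$Y'\to Y$ which is transverse to both $f$ and $f\iota$. Consider a triple
$B\times\bA^1\to\mathcal X\to\mathcal Y$ of smooth $\bA^1$-schemes. Its fibers
over $0$ and $1$ are such base changes, so by homotopy invariance they have the
same class $a_I\in\CH^*(B)$.

We use this twice. First let $\mathcal X$ and $\mathcal Y$ be the deformations of
$X$ and $Y$ to the normal bundles of $B$. Each is the spectrum of an algebra
$\bigoplus_{q\in\Z}\mathcal I^qu^{-q}$, where $\mathcal I$ is the ideal of $B$,
$\mathcal I^q=\Ost$ for $q\le0$, and $u$ is the coordinate on $\bA^1$. The map
$f$ induces $\mathcal X\to\mathcal Y$, with fiber $f$ over $1$ and fiber
$df:E\to F$ over $0$. Next take the family $u\cdot df:E\to F$. We conclude that
$a_I$ equals the class of the triple
\[
B\longrightarrow E\xrightarrow{\ 0\ }F .
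\]
For any $B'\to B$ in $\Sm$, the morphism $F\times_BB'\to F$ is transverse to both
the zero map and the zero section. So this class commutes with pull-back of the
pair $(E,F)$, and (F3) applies.
\end{proof}

\subsection{Splitting by an idempotent}\label{splitting}
Suppose that $f$ is proper and $T$-equivariant. Consider the maps
$f_N:X_N\to Y_N$ of (F5), whose fiber powers are the schemes $(X^I_Y)_N$. By
Proposition \ref{basechange} the classes $\mu_I(f_N)$ are compatible as $N$
varies. They define an equivariant class $\mu_I$, which restricts to the ordinary
one at $N=0$. In this way all the preceding constructions and identities hold
equivariantly. In this subsection we work in equivariant Chow groups with $t$
inverted.

For $\eps\in\CH_T^*(X)[t^{-1}]$ put
\[
\eps^I=\prod_{i\in I}\pr_i^*\eps,\qquad \mu_I^\eps=\eps^I\cap\mu_I .
\]
Define $m_I^\eps$, $n_I^\eps$ and $\rho_I^\eps$ by Definition \ref{classes} and
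\eqref{residual}, with $\mu_I^\eps$ in place of $\mu_I$.

\begin{lem}\label{idempotent}
If $\eps^2=\eps$, then $\eps\cdot\rho_I=\rho_I^\eps$.
\end{lem}

\begin{proof}
Put $\beps=1-\eps$, and let $I=J\sqcup K$. By Proposition \ref{factor} and
excision, $\mu_I-\mu_J\boxtimes\mu_K$ is a sum of classes pushed forward from
diagonals $\{x_i=x_j\}$ with $i\in J$ and $j\in K$. On such a diagonal
$\pr_i^*\eps\cdot\pr_j^*\beps=\pr_i^*(\eps\beps)=0$. Hence
\[
\eps^J\beps^K\cap\mu_I=\mu_J^\eps\boxtimes\mu_K^\beps .
\]
Summing over all decompositions $I=J\sqcup K$ gives $\mu_I$ on the left. Summing
over those with $J\preceq I$ gives $\pr_{\min I}^*\eps\cap\mu_I$. Push the first
sum to $Y$ and the second to $X$:
\[
n_I=\sum_{J\subset I}n_J^\eps\cdot n^\beps_{I\setminus J},\qquad
\eps\cdot m_I=\sum_{J\preceq I}m_J^\eps\cdot f^*n^\beps_{I\setminus J}.
\]
In the second identity we expand $m_J^\eps$ by \eqref{residual}, and then apply
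the first:
\[
\eps\cdot m_I
=\sum_{J'\preceq J\preceq I}\rho_{J'}^\eps\cdot
 f^*\bigl(n^\eps_{J\setminus J'}\,n^\beps_{I\setminus J}\bigr)
=\sum_{J'\preceq I}\rho_{J'}^\eps\cdot f^*n_{I\setminus J'} .
\]
The classes $\eps\cdot\rho_{J'}$ satisfy the same equations by \eqref{residual}.
The lemma follows by induction on $|I|$.
\end{proof}

\subsection{Blowing up the diagonal}\label{blowup}

\begin{prop}\label{twobundles}
For each $I$ and $m$ there is an integer polynomial $P_m$, homogeneous of degree
$\ell_I-\kappa$, such that
\[
\rho_I(f)=P_m\bigl(c(TX),c(f^*TY)\bigr)
\]
for every proper $f:X\to Y$ with $\dim X=m$.
\end{prop}

\begin{proof}
Let $\Delta\subset X\times X$ be the diagonal. Compose the blow-down with
$\id\times f\times\id$ to obtain
\[
\tilde f:\ \tilde X=\mathrm{Bl}_{\Delta\times0}(X\times X\times\bA^1)
\longrightarrow\tilde Y=X\times Y\times\bA^1 .
\]
This is a proper morphism of codimension $\kappa$ in $\Sm$. It is equivariant for
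the weight one action of $T$ on $\bA^1$. The strict transform of
$\Delta\times\bA^1$ is a copy of $X\times\bA^1$. Let $\iota_u:X\to\tilde X$ be
its slice over $u\in\bA^1$, and put $\iota=\iota_0$.

Over $u=1$, the map $\tilde f$ is $\id\times f:X\times X\to X\times Y$, which is
a transverse base change of both $\tilde f$ and $f$. So $\rho_I(\tilde f)$
restricts there to $\pr_2^*\rho_I(f)$. By homotopy invariance,
\begin{equation}\label{recover}
\rho_I(f)=\iota_1^*\rho_I(\tilde f)=\iota^*\rho_I(\tilde f)\quad\text{in }\CH^*(X).
\end{equation}

We compute the last class equivariantly, using the triple
$X\xrightarrow{\iota}\tilde X\to\tilde Y$. From here on $\mu_J$, $\rho_J$ and
$a_J$ are the equivariant classes of this triple. Let $L$ be the tangent line of
$\bA^1$ at $0$, so that $c_1(L)=t$. The map $\tilde f\iota$ is the graph of $f$
in $X\times Y\times0$. The image of $\iota$ is the section $\bP(L)$ of the
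exceptional divisor $\bP(TX\oplus L)$. Hence the two normal bundles satisfy
\[
c(E)=(1+t)\,c(TX\otimes L^{-1}),\qquad c(F)=(1+t)\,c(f^*TY).
\]
In particular
\[
e:=e(E)=(-1)^mt^{m+1}\bigl(1-c_1(TX)\,t^{-1}+c_2(TX)\,t^{-2}-\cdots\bigr)
\]
is invertible in $\CH^*(X)[t^{\pm1}]$. Put
\[
\eps=\iota_*(e^{-1})\in\CH_T^*(\tilde X)[t^{-1}].
\]
The self-intersection formula gives $\iota^*\eps=1$, so
$\eps^2=\iota_*(e^{-1}\iota^*\eps)=\eps$. By Lemma \ref{idempotent},
$\iota^*\rho_J=\iota^*\rho_J^\eps$.

For $J\neq\emptyset$, apply (F2) to $\iota^J$. It shows that $\mu_J^\eps$ is the
push-forward of $e^{-|J|}a_J$ from the diagonal copy of $X$ in
$\tilde X^J_{\tilde Y}$. Thus $m_J^\eps$ and $n_J^\eps$ are the push-forwards of
$e^{-|J|}a_J$ by $\iota$ and $\tilde f\iota$, and
\[
\iota^*m_J^\eps=e^{1-|J|}a_J,\qquad
\iota^*\tilde f^*n_J^\eps=e(F)\,e^{-|J|}a_J .
\]
Applying $\iota^*$ to the recursion which defines $\rho_I^\eps$, we obtain
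\begin{equation}\label{recursion}
\iota^*\rho_I=e^{1-|I|}a_I-e(F)\sum_{J\preceq I,\ J\ne I}
\iota^*\rho_J\cdot e^{-|I\setminus J|}a_{I\setminus J}.
\end{equation}

By Lemma \ref{universal}, each $a_J$ is a polynomial in $t$, $c(TX)$ and
$c(f^*TY)$ which is the same for all $f$ with $\dim X=m$. Likewise $e^{-1}$ is a
universal Laurent polynomial in $t$, because $\CH^*(X)$ vanishes above degree
$m$. By \eqref{recursion} and induction, $\iota^*\rho_I$ is a Laurent polynomial
in $t$ whose coefficients are universal integer polynomials in $c(TX)$ and
$c(f^*TY)$. On the other hand, $\iota^*\rho_I$ lies in the subring
$\CH^*(X)[t]$, and its constant term is $\rho_I(f)$ by \eqref{recover}. So we may
take for $P_m$ the coefficient of $t^0$.
\end{proof}

\subsection{Stabilization}\label{stabilization}

\begin{lem}\label{test}
Let $R\in\Q[c_1,c_2,\dots]$ be homogeneous of degree $d=\ell_I-\kappa\ge0$.
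Suppose that $f_*R(c(f))=0$ for a constant map $f:V\to\bP^{\ell_I}$ from each
$d$-dimensional product $V$ of projective spaces. Then $R=0$.
\end{lem}

\begin{proof}
The degree of the zero-cycle $f_*R(c(f))$ is $\int_VR(c(TV)^{-1})$. The
substitution $c\mapsto c^{-1}$ is an automorphism of $\Q[c_1,c_2,\dots]$, so (F4)
applies.
\end{proof}

Note that these finitely many test maps are proper and of codimension $\kappa$.

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Fix $I$. If $\ell_I<\kappa$, then $\rho_I=0$ and we take $R_I=0$. Otherwise
define integer polynomials $R^{(M)}(c)=P_M(c^{-1},1)$.

Let $f:X\to Y$ be proper. Embed $Y$ as a locally closed subscheme of some
$\bP^N$, with normal bundle $\nu$. By the Euler sequence, the bundle
\[
G=\nu\oplus\bigl(\Omega_{\bP^N}(1)|_Y\bigr)^{\oplus(N+1)}\oplus\Ost_Y^{\oplus q}
\]
satisfies $c(G)\,c(TY)=1$ for every $q\ge0$. Let $Y'$ be the total space of $G$,
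and let $f':X'\to Y'$ be the base change of $f$. Pull-back identifies $\CH^*(X)$
with $\CH^*(X')$, and under this identification
\[
\rho_I(f')=\rho_I(f),\qquad c(TX')=c(f)^{-1},\qquad c(f'^*TY')=1 .
\]
Proposition \ref{twobundles} for $f'$ now gives $\rho_I(f)=R^{(M)}(c(f))$ with
$M=\dim X'$. As $q$ is arbitrary, this holds for all sufficiently large $M$.

Apply this to the finitely many maps of Lemma \ref{test}. It follows that
$R^{(M)}$ is independent of $M$ for large $M$. Call this polynomial $R_I$. Then
$\rho_I(f)=R_I(c(f))$ for every proper $f$, which proves both formulas.

Finally, by induction on $|I|$, the formulas \eqref{target} express
$f_*R_I(c(f))$ through the classes $n_J(f)$ with $J\subset I$. Neither these
classes nor this expression depends on the order of the entries. By Lemma
\ref{test}, $R_I$ is therefore unique and independent of the order.
\end{proof}

\begin{exam}[Double-point formula]
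As a check on \eqref{recursion}, let $\kappa>0$ and $Q_1=Q_2=k$. Then
$a_{\{1\}}=a_{\{2\}}=1$. For the zero map $E\to F$, the excess intersection
formula shows that $\mu_{\{1,2\}}$ is the push-forward of
$e(F\otimes\Ost(-D))$, where $D$ is the exceptional divisor of the blow-up of
$E\times_BE$ along the diagonal. This gives
\[
a_{\{1,2\}}=e(F)-e(E)\,c_\kappa(F-E).
\]
In \eqref{recursion} the two terms $e(F)/e(E)$ cancel, leaving
$-c_\kappa(F-E)$. At $t=0$ this is $-c_\kappa(f)$, and we recover the classical
formula $m_{\{1,2\}}(f)=f^*f_*(1)-c_\kappa(f)$.
\end{exam}

\section{Perspectives}

\subsection{Further problems}
Ohmoto also gives versions of the target formula in $K$-theory and in algebraic
cobordism, the latter depending on a choice of resolutions of the geometric
subsets. We have treated Chow groups only. It is natural to ask whether the
argument extends to those theories. The first step would be to prove
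Propositions \ref{basechange} and \ref{factor} for the lifted classes.

\subsection{Concluding remark}
The geometric subsets enter the proof in Section 5 only through Propositions
\ref{basechange} and \ref{factor}. Kazarian's formulas are thus a formal
consequence of base change and factorization. The singularities of Hilbert
schemes affect the values of the polynomials in Lemma \ref{universal}, but play
no part in their existence.

\end{document}
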